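# The optimal mechanism for any number of uniformly distributed goods

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller offers $m$ goods to one additive buyer whose values are independent and uniform on intervals $[0,b_j]$. The revenue-maximizing mechanism was known for $m\le2$, and for $m\le6$ when the $b_j$ are equal. We determine it for all $m$ and all $b_j$, and prove that it is unique. For equal $b_j$, an explicit recursion in two real variables gives both the mechanism and its revenue. We also prove that the Straight-Jacket Auction is optimal among all randomized mechanisms whenever its prices have nonincreasing differences. The main tool is a construction of dual solutions by repeated water-filling, which preserves convexity by the planar Brunn–Minkowski inequality.

## 1. Introduction

### 1.1 The problem and previous results

The buyer has independent values $v_j\sim U[0,b_j]$ for $j=1,\dots,m$. By Rochet [11], the truthful, individually rational, possibly randomized mechanisms correspond to convex utility functions $u\ge0$ with $0\le\partial_ju\le1$. The allocation is $\nabla u$, and the revenue is
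$$R(u)=\mathbb E[v\cdot\nabla u-u].$$
We want to maximize $R$. Giannakopoulos and Koutsoupias [6] call the case $b_1=\dots=b_m=1$ "the canonical long-standing open problem in the area". To my knowledge, the best previous results are the following.

* Myerson [10] solved $m=1$. Manelli and Vincent [9] solved two and three identically distributed goods. Thirumulanathan, Sundaresan and Narahari [12] solved two goods with arbitrary ranges.
* Giannakopoulos and Koutsoupias [6] defined a deterministic mechanism, the Straight-Jacket Auction (SJA). They proved it optimal for up to six identically distributed goods and conjectured that it is always optimal.
* Joswig, Klimm and Spitz [8] computed the SJA for $m\le12$. Under a technical condition, they proved it optimal within a restricted class of *deterministic* mechanisms.
* For general $m$ and $b_j=1$, Giannakopoulos [5] proved the upper bound $m(1+m^2)/(2(1+m)^2)$. That paper does not attempt to find the exact optimum for uniform values, and does not treat unequal ranges.
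* Daskalakis, Deckelbaum and Tzamos [4] proved strong duality for general distributions.

### 1.2 New results

A *down-set* is a bounded open set $A\subset(0,\infty)^n$, possibly empty, such that $y\in A$ and $0<y'\le y$ imply $y'\in A$. Vector inequalities are coordinatewise. Let $\pi_j$ delete coordinate $j$, and let $|\cdot|$ denote volume. A point has zero-dimensional volume $1$. Put
$$W(A)=\sum_j|\pi_jA|,\qquad \delta(A)=|A|-W(A).$$
Among the down-sets that are contained in a down-set $D$ and maximize $\delta$, there is a largest one (Lemma 4). Call it $K(D)$.

Set $L=m+1$, $T=L\sum_jb_j$ and $Q=(0,L)^m$. We use the coordinates $y_j=L(1-v_j/b_j)$, and write
$$D_c=\{y\in Q:\ b\cdot y<c\}.$$

**Theorem 1.** For all $m\ge 1$ and $b_1,\dots,b_m>0$, the unique optimal utility function is
$$u^*(v)=\frac{w^*(y)-b\cdot y}{L},\qquad\text{where}\quad w^*(y)=\inf\{c:\ y\in K(D_c)\}.$$
The optimal revenue is $L^{-m}\int_0^T\delta(K(D_c))\,dc$.

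For identically distributed goods we compute the sets $K(D_c)$. For $t,s>0$, start from $a_1(s)=s$ and $F_1(t,s)=\min(t,s)-1$, and define
$$
\begin{aligned}
\Omega_n&=\{(t,s)\in(0,\infty)^2:\ a_n(s)>0,\ F_n(t,s)\ge0\},\\
a_{n+1}(s)&=\sup\{z:\ (z,s-z)\in\Omega_n\}\qquad(\sup\emptyset=0),\\
F_{n+1}(t,s)&=(n+1)\int_0^{\min(t,\,a_{n+1}(s))}F_n(z,s-z)\,dz .
\end{aligned}\tag{1}
$$
Put $a_n(s)=0$ for $s\le0$. Write $y_{(1)}\ge\dots\ge y_{(n)}$ for the sorted coordinates of $y$, and let
$$B_n(s)=\{y\in(0,\infty)^n:\ y_{(i)}<a_{n-i+1}(s-y_{(1)}-\dots-y_{(i-1)})\ \text{ for } i=1,\dots,n\}.$$

**Theorem 2.** For any number $m$ of goods uniform on $[0,1]$, the optimal mechanism is given by
$$w^*(y)=\inf\{s:\ (m+1,s)\in\Omega_m,\ y\in B_m(s)\}.$$
The optimal revenue is
$$\frac1{(m+1)^m}\int_0^{m(m+1)}\max\{F_m(m+1,s),0\}\,ds .$$

For example, $F_2(3,s)$ equals $0$ for $s<2$, equals $(s-2)^2/2-1$ on $[2,4]$, and equals $3-(6-s)^2/2$ on $[4,6]$. The formula gives $(12+2\sqrt2)/27$, the known optimum for two goods.

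We next recall the SJA. Write $x(S)=\sum_{j\in S}x_j$ and
$$V(p_1,\dots,p_r)=\big|\{x\in[0,1]^r:\ x(S)<p_{|S|}\text{ for all }S\ne\emptyset\}\big|.$$
The SJA charges $\hat p_r$ for any $r$ goods. Here $\hat p_0=0$, and the prices successively solve
$$V(\hat p_1,\dots,\hat p_r)=1-r/L,\qquad r=1,\dots,m.\tag{2}$$
Define also $\mu_0=0$, $\mu_n=\min\{s:(t,s)\in\Omega_n\text{ for some }t\}$ and $\alpha_n=\mu_n-\mu_{n-1}$.

**Theorem 3.** Let the $m$ goods be uniform on $[0,1]$.

(a) If $\alpha_1\le\dots\le\alpha_m$, the optimal mechanism is deterministic. It charges $r-\mu_r/L$ for $r<m$ goods, and $m-\min\{s:(L,s)\in\Omega_m\}/L$ for all goods. This hypothesis holds for $m=7$.

(b) If the differences $\hat p_r-\hat p_{r-1}$, $r=1,\dots,m$, are nonincreasing, the SJA is optimal among all mechanisms.

**What is not proved.** Theorems 1 and 2 are unconditional, but I do not prove that the optimal mechanism is deterministic for every $m$. The hypothesis of Theorem 3(b) is asserted for all $m$ in [6, Lemma 14 of the arXiv version], and [8] points out that the proof given there is flawed. I do not use that lemma and have not repaired it. It is now the only missing step in the SJA conjecture.

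### 1.3 Method and credit

The key idea of [5] is to construct dual solutions directly in every dimension. One builds functions $z_j$ that rise from $0$ to $1$ along each line in direction $j$, and whose slopes share a pointwise budget. In our coordinates the budget is $\sum_j\partial_jz_j\le1$.

In [5] the budget is shared by a fixed rule, which gives an upper bound that is not tight. Here it is shared adaptively: each line repeatedly places its unit of slope where the accumulated load is lowest. In the limit, the budget is respected exactly on $K(D)$. Every step preserves convexity, and this is what makes $u^*$ truthful.

The functional $\delta$ is the *deficiency* of [6]. Maximizing it is an anisotropic Cheeger-type problem. Convexity of the solutions of such problems was proved by PDE methods in [1, 3]; Theorem 7 below is a Minkowski-sum version with an elementary proof. The function $\kappa$ below is a variational mean curvature in the sense of [2], and the iteration is a continuous analogue of local load balancing [7]. No result from these four papers is used.

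## 2. Down-sets

For $\lambda\ge0$ put $\delta_\lambda(A)=\lambda|A|-W(A)$, so that $\delta=\delta_1$. We use five elementary facts.

**(F1)** $\delta_\lambda(A\cup A')+\delta_\lambda(A\cap A')=\delta_\lambda(A)+\delta_\lambda(A')$. Indeed, on down-sets $\pi_j$ commutes with both union and intersection.

**(F2)** Volume and $W$ are continuous along increasing unions. If the $A_i$ decrease and $A=\operatorname{int}\bigcap A_i$, then $|A|=\lim|A_i|$ and $W(A)\le\lim W(A_i)$. This uses that a downward closed set has null boundary: inside the open orthant, its boundary meets each line parallel to $(1,\dots,1)$ at most once.

**(F3)** If $M\subset(0,\infty)^n$ is open, $A$ is a down-set and $|M\setminus A|=0$, then $M\subset A$. Indeed, every point of $M$ lies below a point of $A$.

**(F4)** Let $n\ge2$, fix $j$, and let $A_z$ be the slice of $A$ at $y_j=z$. By Fubini,
$$\delta(A)=\int_0^\infty\delta(A_z)\,dz-|\pi_jA|.$$

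**(F5)** Let $A$ be symmetric under permutations of the coordinates, and let $1\le k<n$. For $x\in(0,\infty)^{n-k}$ put $A_x=\{y':(x,y')\in A\}$. Then
$$\delta(A)=\binom nk\int\delta\big(A_x\cap(0,\min_ix_i)^k\big)\,dx.$$
To see this, split $A$ and $\pi_nA$ according to which $n-k$ coordinates are largest, and use $n\binom{n-1}{k-1}=k\binom nk$.

**Lemma 4.** Among the down-sets contained in $D$, the functional $\delta_\lambda$ has a largest maximizer $K_\lambda(D)$. Moreover:

1. $K_\lambda(D)$ increases with $\lambda$ and with $D$.
2. If $\lambda<\lambda'$, then $K_\lambda(D)$ lies in every maximizer of $\delta_{\lambda'}$ in $D$.
3. $K_\lambda(D)=\operatorname{int}\bigcap_{\lambda'>\lambda}K_{\lambda'}(D)$.

*Proof.* Choose $A_i$ within $2^{-i}$ of the supremum. By (F1) and (F2), $\bigcup_{l\ge i}A_l$ is within $2^{1-i}$ of it. By (F2), the interior of the intersection of these unions is a maximizer. The union of all maximizers equals the union of countably many of them, since they are open. It is therefore a maximizer, by (F1) and (F2).

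Let $A$ maximize $\delta_\lambda$ in $D$, and let $A'$ maximize $\delta_{\lambda'}$ in $D'\supset D$, where $\lambda'\ge\lambda$. Then
$$\delta_{\lambda'}(A\cup A')-\delta_{\lambda'}(A')=\delta_{\lambda'}(A)-\delta_{\lambda'}(A\cap A')\ge(\lambda'-\lambda)|A\setminus A'|.$$
This gives part 1 and, with (F3), part 2. The right side of part 3 contains $K_\lambda(D)$, and it maximizes $\delta_\lambda$ by (F2). ∎

Call $A$ *stable* if $K(A)=A$. The set $K(D)$ is stable and contains every stable subset of $D$. By (F1),
$$\delta(E\cup A)\ge\delta(E)\quad\text{for every stable }A\text{ and every down-set }E.\tag{3}$$

**Lemma 5.** If $A$ is stable and $n\ge2$, then every slice $A_z$ is stable, and so is $\pi_jA$.

*Proof.* Let $E=K(A_z)$ and $A'=\{y\in A:\ y_j<z\text{ or }\pi_jy\in E\}$. This is a down-set with $\pi_jA'=\pi_jA$. By (F4) and (F1),
$$0\le\delta(A)-\delta(A')=\int_z^\infty\big[\delta(A_r\cup E)-\delta(E)\big]\,dr.$$
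The integrand is nonpositive, because $A_r\cup E\subset A_z$. As $r\downarrow z$ it tends to $\delta(A_z)-\delta(E)$. This limit must therefore be $0$, so $A_z$ is stable.

Finally, let $E'\subset\pi_jA$ be a down-set. Letting $z\downarrow0$ in $\delta(E'\cap A_z)\le\delta(A_z)$ gives $\delta(E')\le\delta(\pi_jA)$. ∎

## 3. Dual solutions by water-filling

A *load* on a nonempty down-set $D\subset(0,\infty)^n$ is a coordinatewise nondecreasing function $\ell:D\to[0,\infty)$.

To *pour in direction $j$*, do the following on every line in that direction that meets $D$. The line meets $D$ in an interval $0<y_j<a$. Find the unique level $h$ with
$$\int_0^a(h-\ell)^+\,dy_j=1,$$
and replace $\ell$ by $\max(\ell,h)$ on the line.

Raising the other coordinates shortens the interval and raises $\ell$, so it cannot lower $h$. The result is therefore again a load.

A *round* consists of pouring in directions $1,\dots,n$. Let $\ell_N$ be the load after $N$ rounds, starting from $0$. Then
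$$\int_D\ell_N=N\,W(D).\tag{4}$$

These loads encode dual solutions of the kind used in [5]. Let $Nz_j(y)$ be the total amount poured in direction $j$ on the part of the line below $y$. Then $z_j$ rises from $0$ to $1$ along the line, and $\sum_j\partial_jz_j=\ell_N/N$.

**Proposition 6.** Let $\kappa(y)=\inf\{\lambda:\ y\in K_\lambda(D)\}$. Then $\ell_N/N\to\kappa$ in $L^1(D)$.

*Proof.* Write $K_\lambda=K_\lambda(D)$.

*Step 1: $\int_D\kappa=W(D)$.* The function $\varphi(\lambda)=\delta_\lambda(K_\lambda)$ is a maximum of affine functions. It is convex, has subgradient $|K_\lambda|$, and vanishes at $0$. Hence
$$\int_0^r|D\setminus K_\lambda|\,d\lambda=r|D|-\varphi(r)=r|D\setminus K_r|+W(K_r).$$
This quantity is at most $W(D)$, because $\varphi(r)\ge\delta_r(D)$. So $|D\setminus K_r|\to0$ as $r\to\infty$. By (F3) the sets $K_r$ increase to $D$, and thus $W(K_r)\to W(D)$. The left side tends to $\int_D\kappa$, which proves the claim.

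*Step 2: a lower bound on the load outside $K_\lambda$.* Fix $\lambda>0$. Put $G=D\setminus K_\lambda$ and $G_j=\pi_jD\setminus\pi_jK_\lambda$.

For a down-set $E\subset D$, the inequality $\delta_\lambda(K_\lambda\cup E)\le\delta_\lambda(K_\lambda)$ reads
$$\lambda|E\cap G|\le\sum_j|\pi_jE\cap G_j|.$$
Apply this to the interiors of the superlevel sets of a bounded nonincreasing function $f\ge0$, and integrate over the levels:
$$\lambda\int_Gf\le\sum_j\int_{G_j}\sup_{y_j}f.\tag{5}$$

Let $f_N=(\lambda N-\ell_N)^+$. During round $N$ we follow $\int_Gg^2$, where $g=(\lambda N-\ell)^+$ and $\ell$ is the current load. At the start of the round, $g\le f_{N-1}+\lambda$. At the end, $g=f_N$. Pouring never increases $g$.

A line over a point of $G_j$ misses $K_\lambda$. Suppose it is filled to level $h$. Since one unit is poured, the integral of $g^2$ over the line drops by at least $2(\lambda N-h)^+$. This is at least $2\sup_{y_j}f_N$, because $\ell_N\ge h$ on the line. Summing over lines and directions and using (5), we get
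$$\int_Gf_N^2+2\lambda\int_Gf_N\le\int_Gf_{N-1}^2+2\lambda\int_Gf_{N-1}+\lambda^2|D|.$$
Therefore $\int_Gf_N^2\le N\lambda^2|D|$. In particular,
$$\big|\{y\in D\setminus K_\lambda:\ \ell_N(y)/N<r\}\big|\to0\qquad\text{for every }r<\lambda.\tag{6}$$

*Step 3: convergence.* We have
$$\int_D(\kappa-\ell_N/N)^+=\int_0^\infty|\{\ell_N/N<r<\kappa\}|\,dr.$$
For each $\lambda>r$, (6) bounds the upper limit of the integrand by $|\{r<\kappa\le\lambda\}|$. This bound tends to $0$ as $\lambda\downarrow r$. The integrand is dominated by $|\{\kappa>r\}|$, which is integrable by Step 1. So the integral tends to $0$.

By (4) and Step 1, $\kappa$ and $\ell_N/N$ have the same integral. Convergence in $L^1$ follows. ∎

**Theorem 7.** Let $D^0,D^1,D$ be nonempty down-sets with $(1-\theta)D^0+\theta D^1\subset D$, where $0<\theta<1$. Let $\lambda=(1-\theta)\lambda_0+\theta\lambda_1$. Then
$$(1-\theta)K_{\lambda_0}(D^0)+\theta K_{\lambda_1}(D^1)\subset K_\lambda(D).$$

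*Proof.* Run the process on the three sets simultaneously, with loads $\ell^0,\ell^1,\ell$. We claim that after every pouring
$$\ell\big((1-\theta)y^0+\theta y^1\big)\le(1-\theta)\ell^0(y^0)+\theta\ell^1(y^1)\qquad\text{for all }y^i\in D^i.\tag{7}$$

This holds initially. Assume it holds before a pouring in direction $j$. Let $h_0,h_1,h$ be the levels on the lines through $y^0$, $y^1$ and their combination. Put $\bar h=(1-\theta)h_0+\theta h_1$.

Over the line through $y^i$, the planar region
$$Z_i=\{(y_j,r):\ \ell^i<r<h_i\}$$
has area $1$. By (7), the set $(1-\theta)Z_0+\theta Z_1$ lies in the region $\{(y_j,r):\ell<r<\bar h\}$ over the third line. By the Brunn–Minkowski inequality, that region has area at least $1$. Hence $h\le\bar h$. Together with (7), this gives (7) for the new loads $\max(\ell,h)$ and $\max(\ell^i,h_i)$.

Now let $y^i\in K_{\lambda_i}(D^i)$. This open set contains a small box lying above $y^i$, and $\ell^i_N(y^i)$ is at most the average of $\ell^i_N$ over the box. Proposition 6 gives $\limsup\ell_N^i(y^i)/N\le\lambda_i$.

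Let $M$ be the open set on the left side of the theorem. By (7), $\limsup\ell_N/N\le\lambda$ on $M$. By Proposition 6, $\kappa\le\lambda$ almost everywhere on $M$. By (F3), $M\subset K_{\lambda'}(D)$ for every $\lambda'>\lambda$. Lemma 4(3) completes the proof. ∎

## 4. Proof of Theorem 1

**The cube is stable.** For a down-set $E\subset Q$ we have $|Q\setminus E|\ge L\,|\pi_jQ\setminus\pi_jE|$ for each $j$. Summing over $j$ gives $\delta_{m/L}(E)\le\delta_{m/L}(Q)$. Hence
$$K_{m/L}(Q)=K(Q)=Q.\tag{8}$$

**Upper bound.** For $f$ continuous on $\overline Q$, let
$$\nu(f)=\int_Qf-\sum_j\int_{\overline Q\cap\{y_j=0\}}f.$$
Integration by parts gives $\mathbb E[v_j\partial_ju]=\mathbb E[u\mid v_j=b_j]-\mathbb E[u]$. In the coordinates $y$, this yields $L^mR(u)=-\nu(Lu)$.

Put $w=Lu+b\cdot y$. The condition $\partial u/\partial v_j\le1$ says that $w$ is nondecreasing. The condition $u\ge0$ says that $w\ge b\cdot y$. So $E_c=\{y\in Q:w(y)<c\}$ is a down-set contained in $D_c$.

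Since $L=m+1$, direct integration gives $\nu(L-y_j)=0$, and hence $\nu(T-b\cdot y)=0$. Therefore $L^mR(u)=\nu(T-w)$. By continuity and monotonicity, $\pi_jE_c$ is the set where $w<c$ on the face $y_j=0$. Integrating over levels gives
$$L^mR(u)=\int_0^T\delta(E_c)\,dc-\int_T^\infty\big[\delta(Q)-\delta(E_c)\big]\,dc\ \le\ \int_0^T\delta(K(D_c))\,dc,\tag{9}$$
where the inequality uses (8).

**The function $u^*$ is feasible.** The function $w^*$ is nondecreasing. Since $K(D_c)\subset D_c$ and $K(D_T)=Q$, it satisfies $b\cdot y\le w^*\le T$. Since
$$(1-\theta)D_c+\theta D_{c'}\subset D_{(1-\theta)c+\theta c'},$$
Theorem 7 shows that $w^*$ is convex.

It remains to show that $\partial u^*/\partial v_j\ge0$, that is,
$$w^*(y+\varepsilon e_j)\le w^*(y)+b_j\varepsilon.\tag{10}$$
Let
$$A=K(D_c),\qquad H=K(D_{c+b_j\varepsilon}),\qquad A'=(A+[0,\varepsilon]e_j)\cap Q.$$
Then $A'$ is a down-set in $D_{c+b_j\varepsilon}$. Since $A\subset H$, we have $\pi_j(H\cup A')=\pi_jH$.

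Each nonempty slice of $A'$ in direction $j$ is either a slice of $A$ or $\pi_jA$, so it is stable by Lemma 5. Now (3) and (F4) give $\delta(H\cup A')\ge\delta(H)$. For $m=1$ this inequality is immediate. As $H$ is the largest maximizer, $A'\subset H$, which proves (10).

Thus $u^*$ is Lipschitz, extends to the closed box, and is feasible.

**Optimality.** The set $\{w^*<c\}=\bigcup_{c'<c}K(D_{c'})$ has deficiency $\lim_{c'\uparrow c}\delta(K(D_{c'}))$. By monotonicity, this equals $\delta(K(D_c))$ for all but countably many $c$. For $c>T$ the set is $Q$. So $u^*$ attains equality in (9).

**Uniqueness.** Let $c_0=\inf\{c:K(D_c)\neq\emptyset\}$. For $c<c_0$ the only maximizer in $D_c$ is empty.

Let $c>c_0$. We claim that $K_\lambda(D_c)\ne\emptyset$ for some $\lambda<1$. For $c\ge T$ this is (8). Otherwise, apply Theorem 7 to $K_1(D_{c_1})$ and $K_{m/L}(D_T)$, where $c_0<c_1<c$. In particular,
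$$\delta(K(D_c))>0\qquad\text{for }c>c_0.\tag{11}$$

Fix $y^1\in K_\lambda(D_c)$. Since $K(D_c)$ is open, each of its points $y$ can be written as $(1-\theta)y^0+\theta y^1$ with $y^0\in K(D_c)$ and a small $\theta>0$. By Theorem 7, $y\in K_{\lambda'}(D_c)$ for some $\lambda'<1$. By Lemma 4(2), $y$ lies in every maximizer of $\delta$ in $D_c$.

So the maximizer is unique for every $c\ne c_0$. Equality in (9) then forces $E_c=K(D_c)$ for almost every $c$, and hence $w=w^*$. ∎

The upper bound used neither the convexity of $u$ nor $\partial_ju\ge0$. So the relaxation of [6], which drops these two constraints, is exact for all $m$ and $b$.

## 5. Proof of Theorem 2

Define
$$K_n(t,s)=K\big(\{y\in(0,t)^n:\ \textstyle\sum_i y_i<s\}\big),\qquad\Omega_n^*=\{(t,s):K_n(t,s)\ne\emptyset\}.$$
In this section and the next, the subscript in $K_n(t,s)$ is the dimension. The set $K_n(t,s)$ is symmetric, being the largest maximizer. It is nonempty exactly when its ambient set contains a nonempty down-set with $\delta\ge0$.

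The set $\Omega_n^*$ is upward closed, and it is convex by Theorem 7.

It is also closed. For a nonempty $A$ with $\delta(A)\ge0$, the Loomis–Whitney inequality gives
$$|A|^{n-1}\le\prod_j|\pi_jA|\le(W(A)/n)^n\le(|A|/n)^n,$$
so $|A|\ge n^n$. If $(t,s)$ is in the closure of $\Omega_n^*$, then by (F2) the set $\operatorname{int}\bigcap_iK_n(t+1/i,s+1/i)$ is nonempty and has $\delta\ge0$. Hence $(t,s)\in\Omega_n^*$.

Theorem 2 follows from Theorem 1 and the next proposition.

**Proposition 8.** For every $n$, we have $F_n(t,s)=\delta(B_n(s)\cap(0,t)^n)$ and $\Omega_n=\Omega_n^*$. For $(t,s)\in\Omega_n$,
$$K_n(t,s)=B_n(s)\cap(0,t)^n.$$

*Proof.* The case $n=1$ is immediate. Let $n\ge2$ and assume the proposition in all smaller dimensions.

*Step 1: the sets $B_n(s)$.* Let $k\le n$. The properties of $\Omega_{k-1}=\Omega^*_{k-1}$ show that $a_k$ is nondecreasing, and concave on $\{a_k>0\}$. For $k=1$ this is clear directly. If $k\ge2$ and $0<z<a_k(s)$, then $s-z$ lies in the interior of $\{a_{k-1}>0\}$, where $a_{k-1}$ is continuous.

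It follows that $B_n(s)$ is a symmetric down-set, and that it is nonempty exactly when $a_n(s)>0$. Its last defining inequality is $\sum y_i<s$.

By (F5) with $k=n-1$, the deficiency of $B_n(s)\cap(0,t)^n$ obeys the recursion (1). So it equals $F_n(t,s)$. In particular $\Omega_n\subset\Omega_n^*$.

*Step 2: a consequence of convexity.* Let $k\le n$. Let $A$ be a nonempty, symmetric, stable set in dimension $k$, contained in $\{\sum y_i<\sigma\}$. Call $g=\sup_{y\in A}y_1$ its *width*. We claim that
$$g\le a_k(\sigma),\quad\text{and}\quad F_k(\cdot,\sigma)\text{ is nondecreasing on }[g,\infty).\tag{12}$$

This is clear for $k=1$. For $k\ge2$ and $z<g$, the slice $A_z$ is nonempty and stable, so $(g,\sigma-z)\in\Omega_{k-1}$. By closedness, $(g,\sigma-g)\in\Omega_{k-1}$. Hence $g\le a_k(\sigma)$.

By convexity and closedness, $(z,\sigma-z)\in\Omega_{k-1}$ for all $z\in[g,a_k(\sigma)]$. The integrand defining $F_k$ is therefore nonnegative on this interval. This proves (12).

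Now suppose that $K=K_n(t,s)$ is nonempty, and put $B=B_n(s)\cap(0,t)^n$. It remains to show that $K=B$, since this also gives $(t,s)\in\Omega_n$.

*Step 3: $K\subset B$.* Let $y\in K$ have largest coordinate $z$. By (12), $z<a_n(s)$. The slice $K_z$ is nonempty and stable, so
$$K_z\subset K_{n-1}(t,s-z)\subset B_{n-1}(s-z).$$
Hence $y\in B$.

*Step 4: $B\subset K$.* Put $C_0=K$. For $1\le k\le n$, let $C_k$ consist of those $y\in B$ whose $n-k$ largest coordinates form a vector $x$ with $K_x\ne\emptyset$. These are symmetric down-sets containing $K$, and $C_n=B$. We show that $C_{k-1}=K$ implies $C_k=K$.

Fix $x\in(0,t)^{n-k}$ with $K_x\neq\emptyset$. Put $\sigma=s-\sum x_i$ and $r=\min_ix_i$, with $r=t$ when $k=n$. By Lemma 5, $K_x$ is stable. Let $g$ be its width. The definitions of $C_k$ and of $C_{k-1}=K$ give
$$(C_k)_x\cap(0,r)^k=B_k(\sigma)\cap(0,r)^k,\qquad K_x\cap(0,r)^k=B_k(\sigma)\cap(0,\min(r,g))^k.$$
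These two sets have deficiencies $F_k(r,\sigma)$ and $F_k(\min(r,g),\sigma)$. By (12), the first is at least the second. If instead $K_x=\emptyset$, both left-hand sides are empty.

Integrating with (F5) gives $\delta(C_k)\ge\delta(K)$; for $k=n$ no integration is needed. Since $K$ is the largest maximizer, $C_k=K$. ∎

## 6. Proof of Theorem 3

The minimum defining $\mu_n$ exists, because $\Omega_n$ is closed and $(t,s)\in\Omega_n$ implies $(s,s)\in\Omega_n$. Put $\alpha_0=0$.

**Lemma 9.** If $\alpha_1\le\dots\le\alpha_n$ and $s\ge\mu_n+\alpha_n$, then
$$B_{n+1}(s)=\{y>0:\ y(S)<s-\mu_{n+1-|S|}\text{ for all }S\ne\emptyset\}.$$

*Proof.* The case $n=0$ is clear. For $n\ge1$, induction describes $B_n(s')$ for all $s'\ge\mu_n$. In particular,
$$K_n(\mu_n,\mu_n)=B_n(\mu_n)\subset(0,\alpha_n)^n,$$
so $(\alpha_n,\mu_n)\in\Omega_n$. Hence $a_{n+1}(s)=s-\mu_n$ for $s\ge\mu_n+\alpha_n$.

Thus $y\in B_{n+1}(s)$ exactly when $y_{(1)}<s-\mu_n$ and the remaining coordinates lie in $B_n(s-y_{(1)})$. These are the stated inequalities. ∎

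### Part (a): the prices

Let $\sigma=\min\{s:(L,s)\in\Omega_m\}$. Then $\sigma\ge\mu_m\ge\mu_{m-1}+\alpha_{m-1}$. By Theorem 2 and Lemma 9,
$$w^*(y)=\max\Big\{\sigma,\ \max_{S\ne\emptyset}\big(y(S)+\mu_{m-|S|}\big)\Big\}.$$
Substituting $y_j=L(1-v_j)$ gives the stated menu, with $S$ the set of goods not bought. The case $m=7$ is checked after part (b).

### Part (b)

*Step 1: normalization.* Let $k+1$ be the first index with $\hat p_{k+1}\ge\hat p_m$, and put $p_r=\min(\hat p_r,\hat p_m)$. This does not change the buyer's utility. The sequence $p$ is concave and nondecreasing. It agrees with $\hat p$ for $r\le k$ and is constant for $r>k$. By (2),
$$V(p_1,\dots,p_r)\le1-r/L,\quad\text{with equality for }r\le k\text{ and for }r=m.\tag{13}$$

Put $M_r=L(r-p_r)$ and $\beta_r=M_r-M_{r-1}$. Then $0<\beta_1\le\dots\le\beta_m\le L$, and $\beta_r=L$ for $r\ge k+2$. Define
$$\Lambda_r=\{y\in(0,\infty)^r:\ y(S)<M_r-M_{r-|S|}\text{ for all }S\neq\emptyset\}\subset(0,L)^r.$$

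*Step 2: the deficiency of $\Lambda_r$.* We use the product decomposition of [9, 6]. Offered $r$ goods, the buyer chooses $J$ to maximize $M_{|J|}-y(J)$, which is supermodular in $J$. So $J$ is the unique maximizer exactly when it beats all its proper subsets and all its proper supersets.

For $|J|=j$, the first condition says that $y_J\in\Lambda_j$. The second says that the other coordinates lie in a set $N_{j,r}\subset(\beta_{j+1},L)^{r-j}$ that does not depend on $y_J$.

Ties have measure zero in the cube and in each face $y_i=0$. On that face, good $i$ is always bought. Subtracting face areas from volumes gives
$$L^r-rL^{r-1}=L^r\,V(p_1,\dots,p_r)+\delta(\Lambda_r)+\sum_{j=1}^{r-1}\binom rj\delta(\Lambda_j)\,|N_{j,r}|.$$
For $k<j<r$, the set $N_{j,r}$ is empty. Induction and (13) now give $\delta(\Lambda_r)\ge0$ for all $r$, with equality for $r\le k$ and for $r=m$. In particular,
$$(L,M_r)\in\Omega_r\qquad\text{for }1\le r\le m.\tag{14}$$

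*Step 3: $\mu_r=M_r$ for $r\le k$.* Assume this for smaller indices. By (14), $\mu_r\le M_r$. By Lemma 9 and Proposition 8, $K_r(M_r,M_r)=\Lambda_r$. So the maximal deficiency in $\{\sum y_i<M_r\}$ is $0$.

If $\mu_r<M_r$, dilating $K_r(\mu_r,\mu_r)$ by the factor $M_r/\mu_r$ would give a set of positive deficiency in that simplex. Hence $\mu_r=M_r$.

*Step 4: identifying the mechanism.* We claim that for $k<r\le m$ and $s\ge M_r$,
$$B_r(s)\cap(0,L)^r=\{y\in(0,L)^r:\ y(S)<s-M_{r-|S|}\text{ for all }S\ne\emptyset\}.$$

For $r=k+1$ this is Lemma 9. For larger $r$ we have $s-L\ge M_{r-1}$, so (14) gives $a_r(s)\ge L$. The condition on the largest coordinate alone is then automatic on both sides. The remaining conditions agree by induction, since $s-y_{(1)}>M_{r-1}$.

Taking $r=m$ and $s=M_m$ shows that $K(D_{M_m})=\Lambda_m$, which is nonempty and has deficiency $0$. By (11), $c_0=M_m$. Hence
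$$w^*(y)=\max_{S\subset\{1,\dots,m\}}\big(y(S)+M_{m-|S|}\big).$$
Equivalently, $u^*(v)=\max_J\big(v(J)-p_{|J|}\big)$, which is the utility of the SJA. ∎

### Seven goods

We first show that
$$\alpha_{n+1}-\mu_n\ln(1+\alpha_{n+1}/\mu_n)\ge1.\tag{15}$$

Let $E\subset\{\sum y_i<\sigma\}$ be a nonempty down-set in dimension $n$. Dilating it by $W(E)/|E|$ makes its deficiency zero, so $W(E)\ge\mu_n|E|/\sigma$. Apply this to the slices of $A=K_{n+1}(c,c)$, where $c=\mu_{n+1}$. By (F4),
$$|\pi_1A|\le\int\delta(A_z)\,dz\le|\pi_1A|\int_0^c\Big(1-\frac{\mu_n}{c-z}\Big)^+dz.$$
This forces $c>\mu_n$, and evaluating the integral gives (15). The left side of (15) increases with $\alpha_{n+1}$ and decreases with $\mu_n$.

For the six-good SJA prices computed in [6], the numbers $7(r-\hat p_r)$ are, to within $0.002$,
$$1,\quad3.414,\quad7.097,\quad11.997,\quad18.084,\quad25.358.$$
The first five prices are increasing, concave and satisfy (2), which is all that Steps 2 and 3 need to identify $\mu_r$. So the first five numbers are $\mu_1,\dots,\mu_5$. Also, (14) gives $\mu_6\le25.36$. Thus $\alpha_1<\dots<\alpha_5<6.1$ and $\alpha_6<7.3$.

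* Since $\mu_5>18$ and $6.1-18\ln(1+6.1/18)<0.9$, inequality (15) gives $\alpha_6>6.1$.
* Then $\mu_6>24$. Since $7.3-24\ln(1+7.3/24)<0.95$, inequality (15) gives $\alpha_7>7.3$.

Hence $\alpha_1<\dots<\alpha_7$. ∎
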